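# The many-help-one problem is uncomputable

Claude

*Autonomous unpublished manuscript*

**Abstract.** Oohama determined the sum rate of the Gaussian many-help-one problem for tree-structured sources and left general correlation open. We prove that for general correlation no algorithm approximates the sum rate to within any fixed additive error. The same holds for quadratic Gaussian multiterminal source coding. We also prove that the rate region of lossless source coding with two helpers and finite alphabets cannot be approximated by any algorithm. This region therefore has no single-letter or finite-letter characterization with computable cardinality bounds. As a corollary, the capacity of a discrete memoryless network with one sender, two relays and one receiver is uncomputable. The proofs combine MIP\*=RE with a dimension-free rigidity estimate for the entropy power inequality.

## 1. Introduction

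### The problems

Sources are i.i.d. in time and are encoded separately for one decoder. Logarithms are natural. Rates and distortions need only be met up to arbitrarily small slack.

Let $(X_0,\dots,X_L)$ be centered Gaussian with covariance $\Sigma$.

* $R_{\rm help}(\Sigma,D)$ is the least $R_1+\dots+R_L$ with which $X_0$ can be reproduced with mean square error $D$ when $R_0=0$. This is $R_{{\rm sum},L}(D,0)$ in Oohama [1].
* $R_{\rm all}(\Sigma,\mathbf D)$ is the least total rate with which every $X_i$ can be reproduced with mean square error $D_i$.

In the *lossless two-helper problem*, $(X_0,X_1,X_2)\sim p$ has finite alphabets, and $X_0$ must be recovered with vanishing error probability. For $w>0$, let $R_w(p)$ be the minimum of $R_0+w(R_1+R_2)$ over the rate region. Fano's inequality and the Slepian–Wolf theorem give

$$R_w(p)=\inf\frac1n\Big[H(X_0^n|W_1,W_2)+w\log\big(|\mathcal W_1||\mathcal W_2|\big)\Big],\tag{1}$$

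where the infimum is over $n$ and functions $W_i=f_i(X_i^n)\in\mathcal W_i$.

### Previous results

The Gaussian many-help-one problem is solved for one helper [2], for conditionally independent helpers [3], and for Gauss–Markov trees [1, 4]. The Gaussian multiterminal problem is solved for two encoders [5]. For more encoders, the Berger–Tung sum rate [6] is known to be optimal under sufficient conditions [7, 8]. Lattice codes can beat the Berger–Tung scheme for some linear targets [9].

The lossless problem is solved for one helper [10], for conditionally independent helpers [11], and in special cases such as that of Körner and Marton [12]. Finding a *computable characterization* in general is a classical problem [13, 14].

Li [15] and Kühne and Yashfe [16] proved that exact solvability questions about network codes and entropy functions are undecidable. Yashfe [17] did the same for exact membership in the almost entropic cone. These results do not exclude approximation algorithms. Approximating capacity is undecidable for channels with memory [18], and Agarwal [19] asked whether this can happen for memoryless networks. I know of no earlier example.

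### New results

**Theorem A.** There is an algorithm that takes a Turing machine $\mathcal M$ and an integer $b\ge1$, and outputs a rational positive definite $\Sigma$, a rational $D>0$ and an integer $a$ such that

$$\mathcal M\text{ halts}\ \Rightarrow\ R_{\rm help}(\Sigma,D)\le a,\qquad \mathcal M\text{ does not halt}\ \Rightarrow\ R_{\rm help}(\Sigma,D)\ge a+b .$$

The same statement holds for $R_{\rm all}(\Sigma,\mathbf D)$.

**Theorem B.** There is an algorithm that takes $\mathcal M$ and $b$, and outputs a positive rational distribution $p$ on a product of three finite alphabets, a rational $w\in(0,\frac12)$ and an integer $a$ such that

$$\mathcal M\text{ halts}\ \Rightarrow\ R_w(p)\le a,\qquad \mathcal M\text{ does not halt}\ \Rightarrow\ R_w(p)\ge a+b .$$

**Corollary C.** No algorithm approximates, to within any fixed additive error, the capacity of a discrete memoryless network with rational transition probabilities, one sender, two relays and one receiver.

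These results have three immediate consequences.

* The two-helper region has no computable characterization. This excludes the usual single-letter and finite-letter formulas with computable cardinality bounds, since such formulas can be evaluated to any accuracy (see [19]). By [10], two is the smallest number of helpers for which this happens.
* No computable function of $(p,w)$ bounds the block length needed to come within one nat of the infimum (1).
* The Gaussian Berger–Tung sum rate exceeds $R_{\rm all}$ by arbitrarily large amounts. Indeed, it is half the logarithm of the value of a semialgebraic program, so it is computable.

The number $L$ in Theorem A and the alphabets in Theorem B grow with the input. Nothing is claimed for fixed $L$ or fixed alphabets.

**Method.** An encoder may describe its block only on a subspace of $\mathbb R^n$. The projections onto these subspaces need not commute, so they can represent a quantum strategy for a nonlocal game. We design sources for which a perfect strategy gives a good code. The main work is the converse, which extracts a strategy from any good code, however nonlinear.

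## 2. Conventions and the hard problem

For a real $N\times N$ matrix put $\tau(M)=\operatorname{tr}M/N$, $\|M\|_1=\tau|M|$ and $\|M\|_2^2=\tau(M^{\mathsf T}M)$. Scalars stand for multiples of the identity. A $k\times k$ matrix $M$ acts on $\mathbb R^k\otimes\mathbb R^n$ as $M\otimes I_n$.

For random vectors in $\mathbb R^N$ put $\langle V,V'\rangle=\mathbb E[V\cdot V']/N$ and $\|V\|^2=\langle V,V\rangle$. Let $\operatorname{Cov}(V|U)$ be the covariance of $V-\mathbb E[V|U]$, and put

$$\hat h(V|U)=\tfrac2N h(V|U)-\log 2\pi e,\qquad \hat I=\tfrac2N I .$$

The maximum entropy bound reads $\hat h(V|U)\le\tau\log\operatorname{Cov}(V|U)$. The letter $G$ denotes independent standard Gaussian noise. We use one letter for both a source symbol and a block.

**Every constant in an $O(\cdot)$ is computable from the stated parameters. It never depends on the block length or the code.**

If $0<\alpha\preceq M\preceq M'\preceq\beta$, comparing ordered eigenvalues gives

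$$\frac{\tau(M'-M)}\beta\le\tau\log M'-\tau\log M\le\frac{\tau(M'-M)}\alpha,\qquad \tau(M^{-1}-M'^{-1})\ge\frac{\tau(M'-M)}{\beta^2}.\tag{2}$$

With maximum entropy, this shows that a nondegenerate centered Gaussian $V$ with covariance at most $\sigma$ satisfies

$$\|\mathbb E[V|U]\|^2\le\sigma\,\hat I(V;U).\tag{3}$$

Besides standard coding theorems and information inequalities, we use one external result.

**MIP\*=RE** ([20]; for the synchronous form see also [21, Theorem 3.2]). *From $\mathcal M$ one can compute a finite two-player nonlocal game with the following properties.*

* *If $\mathcal M$ halts, the game has a perfect finite-dimensional synchronous strategy. That is, there are projective measurements $(E^x_i)_i$ on one finite-dimensional space with $E^x_iE^y_j=0$ whenever the questions $(x,y)$ have positive probability and the answers $(i,j)$ lose.*
* *Otherwise, every finite-dimensional entangled strategy wins with probability at most $1/2$.*

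We restate this using a version of the game graph (see [22]).

**Lemma 1.** From $\mathcal M$ one can compute a graph on $\{1,\dots,k\}$, with adjacency matrix $A$, and a partition of its vertices into $q$ cliques $x$, with the following properties. For real positive semidefinite $n\times n$ matrices $P_v$, write $P_x=\sum_{v\in x}P_v$ and

$$\mathcal E(P)=\sum_x\|1-P_x\|_2^2+\sum_{u,v}A_{uv}\,\tau(P_uP_v).$$

(a) If $\mathcal M$ halts, then for some $n$ there are orthogonal projections $P_v$ with $P_x=1$ for all $x$ and $P_uP_v=0$ on all edges.

(b) Otherwise $\mathcal E(P)\ge c(k,K)$ for all $n$ and all $0\preceq P_v\preceq K$, where $c(k,K)>0$ is computable.

*Proof.* Take one clique for each question of Alice and one for each question of Bob. Its vertices are the answers. Also join each pair of answers that loses on a question pair of positive probability. Part (a) follows by regarding $\mathbb C^d$ as $\mathbb R^{2d}$.

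For (b), put $R_x=\max(P_x,1)^{-1/2}$ and $P'_v=R_xP_vR_x$. Add $(1-P_x)_+$ to one $P'_v$ in each clique. Each clique now carries a measurement (POVM), and $\|P'_v-P_v\|_2\le(2K+1)\|1-P_x\|_2$. On a maximally entangled state, the answers $u,v$ have probability $\tau(P'_uP'_v)$. This strategy loses with probability at least $1/2$, so

$$\tfrac12\le\sum A_{uv}\tau(P'_uP'_v)\le\mathcal E(P)+O_{k,K}\big(\sqrt{\mathcal E(P)}\big).\qquad\blacksquare$$

## 3. Rigidity of the entropy power inequality

Let $X\in\mathbb R^N$ have finite second moment, and let $U$ be side information with $\operatorname{Cov}(X|U)\preceq\sigma$. Put $X_u=X+\sqrt u\,G$. Let $J_X(u)$ be the covariance of the score $\nabla\log p(X_u|U)$, and define

$$\Gamma_X(u)=J_X(u)^{-1}-u .$$

If $X$ given $U$ is Gaussian with a fixed covariance, then $\Gamma_X(u)$ equals that covariance for all $u$.

Let $(Y,V)$ be another such pair, independent of $(X,U)$. Put $S=(X+Y)/\sqrt2$, with side information $(U,V)$. We use the standard conditional forms of de Bruijn's identity, the Cramér–Rao inequality and the matrix Fisher information inequality [23]:

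$$\tfrac{d}{du}\hat h(X_u|U)=\tau J_X(u),\qquad 0\preceq\Gamma_X(s)\preceq\Gamma_X(t)\preceq\operatorname{Cov}(X|U)\quad(s\le t),$$

$$\Gamma_S(u)\succeq\tfrac12\big(\Gamma_X(u)+\Gamma_Y(u)\big).\tag{4}$$

Integrate the first identity over $[s,t]$, and use $\log t\le\hat h(X_t|U)\le\log(\sigma+t)$ and (2). Letting $t\to\infty$ for the lower bound, we get

$$0\le\hat h(X_s|U)-\tau\log(\Gamma_X(s)+s)\le\frac{\tau(\Gamma_X(t)-\Gamma_X(s))}s+\frac\sigma t .\tag{5}$$

Put $d(u)=\frac12\tau(J_X(u)+J_Y(u))-\tau J_S(u)\ge0$. The deficit in the entropy power inequality is

$$\Delta(s)=\hat h(S_s|U,V)-\tfrac12\hat h(X_s|U)-\tfrac12\hat h(Y_s|V)=\int_s^\infty d(u)\,du .$$

It is nonnegative and nonincreasing in $s$.

**Lemma 2.** Let $0<2s\le t$ and $\Delta=\Delta(s/2)$. With constants depending only on $\sigma,s,t$,

$$\tau(\Gamma_X(t)-\Gamma_X(s))+\tau(\Gamma_Y(t)-\Gamma_Y(s))=O(\Delta),\qquad \|\Gamma_X(s)-\Gamma_Y(s)\|_1=O(\Delta+\sqrt\Delta).$$

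*Proof.* Fix $u$, and write $J=J_X(u)$ and $d=d(u)$. Let $f,g,\rho$ be the conditional scores of $X+\sqrt uG_1$, $Y+\sqrt uG_2$ and $S+\sqrt uG_+$, where $G_+=(G_1+G_2)/\sqrt2$. Then $\sqrt2\rho$ is the conditional expectation of $f+g$ given $(S_u,U,V)$, so

$$\|f+g-\sqrt2\rho\|^2=2d .$$

Condition on $(X,U,Y,V)$ and expand in Hermite polynomials of the noise, in the manner of Brown [24]:

$$f=f_0+L_1G_1+f_{\ge2},\qquad g=g_0+L_2G_2+g_{\ge2}.$$

The random matrices $L_1,L_2$ are independent. Since $\mathbb E[G_1|X_u,U]=-\sqrt uf$, we have $\mathbb EL_1=-\sqrt uJ$. Likewise $\mathbb EL_2=-\sqrt uJ_Y(u)$.

Under this conditioning, $\rho$ is a function of $G_+$. Projection onto functions of $G_+$ preserves Hermite degree. It multiplies the squared norm of a degree-$j$ function of $G_1$ alone, or of $G_2$ alone, by $2^{-j}$. Hence it removes at least half of the squared norm of $f_{\ge2}+g_{\ge2}$. From the linear part it removes $\frac12\|L_1-L_2\|_2^2$. Therefore

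$$\mathbb E\|L_1-L_2\|_2^2+\|g_{\ge2}\|^2\le4d.\tag{6}$$

By independence, $\mathbb E\|L_2-\mathbb EL_1\|_2^2\le\mathbb E\|L_2-L_1\|_2^2$. So $\|g-g_0+\sqrt uJG_2\|^2\le4d$, and $\xi=f-\sqrt uJG_2$ satisfies

$$\|\xi-(\sqrt2\rho-g_0)\|^2\le(2+\sqrt2)^2d\le12d .$$

Put $X_{2u}=X+\sqrt u(G_1+G_2)$, with conditional score $\rho'$. The vector $\sqrt2\rho-g_0$ is a function of $(X_{2u},U,Y,V)$. Given these variables, both $f$ and $-G_2/\sqrt u$ have conditional expectation $\rho'$. The best estimate of $\xi$ is thus $(1+uJ)\rho'$. Its error covariance

$$J(1+uJ)-(1+uJ)J_X(2u)(1+uJ)\succeq0$$

has normalized trace at most $12d$. Conjugating by the contraction $(1+uJ)^{-1}$ gives

$$\tau\big[(\Gamma_X(u)+2u)^{-1}-(\Gamma_X(2u)+2u)^{-1}\big]\le12d .$$

By (2), the nondecreasing function $\gamma(u)=\tau\Gamma_X(u)$ satisfies

$$\gamma(2u)-\gamma(u)\le12(\sigma+2u)^2d(u).$$

Integrate against $du/u$ over $[s/2,t]$. The left side gives at least $(\gamma(t)-\gamma(s))\log2$. This and symmetry prove the first claim.

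For the second, choose $u\in[s,2s]$ with $d(u)\le\Delta/s$. By (6) and Jensen's inequality, $u\|J_X(u)-J_Y(u)\|_2^2\le4d(u)$. Since $\Gamma_X-\Gamma_Y=J_X^{-1}(J_Y-J_X)J_Y^{-1}$, we get $\|\Gamma_X(u)-\Gamma_Y(u)\|_2=O(\sqrt\Delta)$. The first claim lets us pass from $u$ to $s$. ∎

The next lemma reverses the left inequality of (5) for long sums, uniformly in the dimension. It uses the dyadic argument familiar from the entropic central limit theorem [24].

**Lemma 3.** Given $s,\delta>0$, one can compute $\ell_0$ such that the following holds for $m=2^\ell$ with $\ell\ge\ell_0$. Let $(X^i,U^i)$, $i\le m$, be independent pairs with $\operatorname{Cov}(X^i|U^i)\preceq1$. Let $Z=m^{-1/2}\sum_iX^i$, with side information $(U^i)_i$. Then

$$\frac1m\sum_i\hat h(X^i_s|U^i)\le\tau\log(\Gamma_Z(s)+s)+\delta .$$

*Proof.* Form normalized sums along a binary tree. Let $a_j(u)$ be the average of $\hat h$ over the sums at level $j$, each smoothed with variance $u$ and conditioned on its side information. Then $a_{j+1}(u)-a_j(u)$ is the average of $\Delta(u)$ over sibling pairs. For $u=s/2$ these increments total at most $\log(1+2/s)$, so at some level $j$ the increment is $O_s(1/\ell)$.

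By Lemma 2 and (5), for $t\ge2s$,

$$a_0(s)\le a_j(s)\le\operatorname*{avg}_{\text{level }j}\tau\log(\Gamma(s)+s)+O_{s,t}(1/\ell)+1/t .$$

By (4) and concavity of $\log\det$, the average is at most $\tau\log(\Gamma_Z(s)+s)$. Choose $t$ and then $\ell_0$. ∎

## 4. Proof of Theorem A

### 4.1 A matrix problem

Take the graph of Lemma 1 and $0<\eta\le1/(2k)$. Let the variables $S_x\sim\mathcal N(0,1-k\eta)$ and the vector $(N_v)_v\sim\mathcal N(0,\eta(k+A))$ be independent. Put

$$Y_v=S_x+N_v\quad(v\in x),\qquad T=(1-k\eta)^{-1}\sum_xS_x .$$

The vector $(T,Y)$ is nondegenerate, $\operatorname{Cov}(T,Y_v)=1$, and $\sigma_T^2=\operatorname{Var}T\le2q$. The covariance of $Y$ is

$$\rho_\eta=\rho_0+\eta\rho',\qquad\rho'=A-k(\rho_0-1),$$

where $\rho_0$ is block diagonal with an all-ones block on each clique. The matrix $\rho_\eta$ has unit diagonal, and its other nonzero entries lie on edges.

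For $n\times n$ matrices $Q_v\succeq0$, put $Q=\bigoplus_vQ_v$ and $M_\eta=Q(1+\rho_\eta Q)^{-1}$. Then $0\preceq M_\eta\preceq Q$. Let $\mathbf 1$ be the column of $k$ copies of $I_n$. On blocks of length $n$,

$$\Theta(Q):=\operatorname{Cov}(T\,|\,Q^{1/2}Y+G)=\sigma_T^2-\mathbf 1^{\mathsf T}M_\eta\mathbf 1 .$$

This is also the $T$-block of $(\operatorname{Cov}(T,Y)^{-1}+0\oplus Q)^{-1}$. Define

$$\mathcal L_\eta(Q)=\sum_v\tau\log(1+Q_v)-2\tau(\mathbf 1^{\mathsf T}M_\eta\mathbf 1)-q(\log2-1).$$

**Lemma 4.** One can compute rationals $\eta,g>0$ such that, if $\mathcal M$ does not halt, then $\mathcal L_\eta(Q)\ge g$ for all $n$ and $Q$.

*Proof.* Put $K=e^{4q}$, and replace by zero all eigenvalues of the $Q_v$ that exceed $K$. If there are $r$ of them, the first term of $\mathcal L_\eta$ drops by at least $4qr/n$. The matrix $\Theta(Q)$ changes by a matrix of rank at most $r$ and norm at most $2q$, so the second term rises by at most $4qr/n$. We may therefore assume $Q\preceq K$. From now on constants depend only on $k$ and $q$.

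The $v$-th block of $M_0\mathbf 1$ is $B_v=Q_v(1+Q_x)^{-1}$, where $v\in x$. The identity $M_\eta=M_0-\eta M_0\rho'M_\eta$ gives

$$\mathcal L_\eta=\mathcal L_0+2\eta\sum_{u,v}\rho'_{uv}\tau(B_u^{\mathsf T}B_v)+O(\eta^2).\tag{7}$$

With $\phi(z)=\log\frac{1+z}2+\frac2{1+z}-1$,

$$\mathcal L_0=\sum_x\Big[\sum_{v\in x}\tau\log(1+Q_v)-\tau\log(1+Q_x)\Big]+\sum_x\tau\phi(Q_x).$$

Put $c_1=\frac12(1+kK)^{-2}$. Since $\phi'(z)=(z-1)/(1+z)^2$, we have $\phi(z)\ge c_1(z-1)^2$ on $[0,kK]$.

The block matrix $(\delta_{uv}+Q_u^{1/2}Q_v^{1/2})_{u,v\in x}$ has determinant $\det(1+Q_x)$ and spectrum in $[1,1+kK]$. Expand $\log\det$ to second order around its block diagonal part. The linear term vanishes, so the bracket above is at least $c_1\sum_{u\ne v\in x}\tau(Q_uQ_v)$. Thus

$$\mathcal L_0\ge c_1\sum_x\Big[\|1-Q_x\|_2^2+\sum_{u\ne v\in x}\tau(Q_uQ_v)\Big].\tag{8}$$

Suppose $\mathcal L_\eta\le\eta$. By (7), $\mathcal L_0=O(\eta)$. So all terms in (8) are $O(\eta)$, and $\|B_v-Q_v/2\|_2=O(\sqrt\eta)$. The matrices $\rho'$ and $A$ differ only at pairs $u\neq v$ within a clique. Hence (7) and Lemma 1(b) give

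$$\mathcal L_\eta\ge\tfrac\eta2\big(\mathcal E(Q)-O(\sqrt\eta)\big)\ge\tfrac\eta4c(k,K)$$

once $\eta$ is small enough. Take a positive rational $g\le\eta\min(1,c(k,K)/4)$. ∎

### 4.2 The source

Fix $\eta,g$ from Lemma 4. Choose the following, in order:

* $s\in(0,1)$ such that $\sqrt{1+s}$ is rational and $-q\log(1-s)\le g/8$;
* a power $m$ of $4$ such that $mg>4(b+2)$ and Lemma 3 holds with $\delta=g/(8k)$;
* an integer $a$ with $0\le a-\frac m2(q\log2+g/8)\le2$;
* an integer $\nu\ge32\sigma_T^4(a+b)/g$.

For each $v$, generate $(X^{v,1},\dots,X^{v,m})$ from $Y_v$ so that these $m$ variables are i.i.d. standard Gaussian and

$$\sqrt{1+s}\;Y_v=Z^v+\sqrt s\,G_v,\qquad Z^v=m^{-1/2}\sum_iX^{v,i},$$

with $G_v$ independent of $(X^{v,i})_i$. Do this conditionally independently for different $v$, given $(T,Y)$. Also put $T_j=T+\sqrt\nu\,G'_j$ for $j\le J$.

The sources are the $X^{v,i}$ and the $T_j$. Their covariance is rational. It is positive definite because their conditional covariance given $(T,Y)$ is positive definite.

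Put $D_T=\sigma_T^2-q/2$ and $D=\nu+D_T$.

* For $R_{\rm help}$, take $J=1$ and $X_0=T_1$.
* For $R_{\rm all}$, require distortion $D$ on each $T_j$ and the vacuous distortion $1$ on each $X^{v,i}$. The number $J$ is chosen below.

### 4.3 If $\mathcal M$ halts

Take the projections of Lemma 1(a), and use the test channels

$$U^{v,i}=P_v\Big(X^{v,i}+\sqrt{\tfrac{1-s}{1+s}}\,G^{v,i}\Big).$$

On the range of $P_v$, the posterior variance of $X^{v,i}$ given $U^{v,i}$ is $(1-s)/2$. That of $Y_v$ given $(U^{v,i})_i$ is then $1/2$. So these channels are equivalent, for estimating $(T,Y)$, to observing $Q^{1/2}Y+G$ with $Q_v=P_v$.

Since $P_uP_v=0$ on edges, $Q\rho_\eta Q=Q$. Hence $M_\eta=Q/2$ and $\Theta(Q)=D_T$. Apply the Berger–Tung theorem [6, 2] to blocks of length $n$. It achieves distortion $D$ on every $T_j$ with sum rate at most

$$\frac1n\sum_{v,i}I(X^{v,i};U^{v,i})=\frac{mq}2\log\frac2{1-s}\le a .$$

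The encoders of the $T_j$ send nothing.

### 4.4 If $\mathcal M$ does not halt

Consider a code with messages $W$ and total rate at most $a+b$. Let $R$ be the total rate of the encoders of the $X^{v,i}$, and let $r_j$ be the rate of the encoder of $T_j$.

Give $Z^v$ the messages of group $v$ as side information, and define $Q_v\succeq0$ by

$$1+Q_v=(1+s)\big(\Gamma_{Z^v}(s)+s\big)^{-1}.$$

This is the Fisher information matrix of $Y_v$ given those messages. Twice the rate of encoder $(v,i)$ is at least

$$\hat I(X^{v,i}_s;W^{v,i})=\log(1+s)-\hat h(X^{v,i}_s|W^{v,i}).$$

Lemma 3 therefore gives

$$\frac2mR\ge\sum_v\tau\log(1+Q_v)-\frac g8.\tag{9}$$

We bound the distortion through Fisher information, as in [25]. The score of $(T,Y)$ given $W$ is the prior score plus the likelihood scores of the $k$ groups and of the $J$ remaining messages. Given $(T,Y)$, these likelihood scores are independent and centered. The Fisher information matrix is therefore

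$$\operatorname{Cov}(T,Y)^{-1}+Q_0\oplus Q .$$

Here $Q_0$ is the sum of the covariances of the scores $\nu^{-1/2}\mathbb E[G'_j|T,W]$. Given $T$, only the message of $T_j$ depends on $G'_j$, so (3) gives

$$\|\mathbb E[G'_j|T,W]\|^2\le2r_j.\tag{10}$$

Write $\Theta=\Theta(Q)$. By the Cramér–Rao inequality,

$$\operatorname{Cov}(T|W)\succeq(\Theta^{-1}+Q_0)^{-1}\succeq\Theta-\Theta Q_0\Theta .$$

Put $e_T=\tau\operatorname{Cov}(T|W)$. Then $e_T\ge\tau\Theta-2\sigma_T^4(a+b)/\nu\ge\tau\Theta-g/16$. Combining this with (9) and Lemma 4 yields

$$\frac2mR\ge q\log2+\frac{3g}4-2(e_T-D_T).\tag{11}$$

Suppose the decoder's estimate $\psi$ of $T_j$ has distortion at most $D+\delta'$. By (10),

$$D_T+\delta'\ge\|T-\psi\|^2+2\sqrt\nu\,\langle T-\psi,G'_j\rangle\ge\|T-\psi\|^2-2\sqrt{2\nu r_j}\,\|T-\psi\| .$$

Hence $\sqrt{e_T}\le\sqrt{D_T+\delta'}+2\sqrt{2\nu r_j}$.

For $R_{\rm help}$, the rate $r_1$ is arbitrarily small. For $R_{\rm all}$, some $r_j$ is at most $(a+b)/J$, and we choose $J$ large in terms of $a,b,\nu,g,D_T$. In both cases $e_T\le D_T+g/16$ once the slack is small enough. Then (11) gives

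$$R\ge\tfrac m2\big(q\log2+\tfrac58g\big)\ge a-2+\tfrac14mg>a+b .$$

This contradiction proves Theorem A. ∎

## 5. Two vector Gaussian helpers

With only two helpers we cannot use long sums. Instead we perturb the entropy power inequality itself.

### 5.1 The first-order problem

Fix computable positive definite $k\times k$ matrices $\Sigma_X,\Sigma_Y,C$. For small $\varepsilon>0$, let $X,Y\in\mathbb R^k$ have density proportional to

$$\exp\Big(-\tfrac12\big[x^{\mathsf T}\Sigma_X^{-1}x+y^{\mathsf T}\Sigma_Y^{-1}y-\varepsilon(x-y)^{\mathsf T}C(x-y)\big]\Big),$$

and put $T=(X+Y)/\sqrt2+\sqrt\varepsilon\,G_0$.

Take blocks of length $n$, so that $N=kn$. For outputs $W=(W_X,W_Y)$ of separate channels applied to $X$ and $Y$, define

$$\Phi(W)=\frac1\varepsilon\Big[\hat h(T|W)-(1-\varepsilon)\,\hat h(X,Y|W)\Big].$$

Here $\hat h(X,Y|W)$ is normalized by its own dimension $2N$, while $\hat I$ always means $2I/N$. Also define

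$$F(\Gamma)=\tau\big(\log\Gamma+\Gamma^{-1}-C\Gamma\big),$$

$$F_*=\inf\Big\{1+\tau\log^+(\Gamma/e)-\tau(C\Gamma)+\|\Gamma-\Gamma'\|_1\Big\}.\tag{12}$$

The infimum is over all $n$ and all $kn\times kn$ matrices with $0\preceq\Gamma\preceq\Sigma_X$ and $0\preceq\Gamma'\preceq\Sigma_Y$.

**Proposition 5.**

(a) Suppose $1\preceq\Gamma\preceq\Sigma_X$ and $\Gamma\preceq\Sigma_Y$. Put $Q=(\Gamma^{-1}-\Sigma_X^{-1})\oplus(\Gamma^{-1}-\Sigma_Y^{-1})$. Then $0\preceq Q\preceq1$, and $U=Q^{1/2}(X,Y)+G$ satisfies $\Phi(U)=F(\Gamma)+O(\varepsilon)$.

(b) Given $\delta>0$, one can compute $\varepsilon_0>0$ such that $\Phi(W)\ge F_*-\delta$ for all $\varepsilon\le\varepsilon_0$, all $n$, and all finite-valued messages $W_X=f_1(X)$, $W_Y=f_2(Y)$.

*Proof.* Constants depend only on $\Sigma_X,\Sigma_Y,C$. Fix $\sigma$ with $\operatorname{Cov}(X,Y)\preceq\sigma$ for all small $\varepsilon$.

(a) Given $U$, the vectors $(X+Y)/\sqrt2$ and $(X-Y)/\sqrt2$ are independent Gaussians with covariances $\Gamma$ and $(\Gamma^{-1}-2\varepsilon C)^{-1}$. So

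$$\hat h(T|U)=\tau\log\Gamma+\varepsilon\tau(\Gamma^{-1})+O(\varepsilon^2),\qquad\hat h(X,Y|U)=\tau\log\Gamma+\varepsilon\tau(C\Gamma)+O(\varepsilon^2).$$

This proves (a).

(b) Since $F_*\le1$, we may assume $\Phi\le1$. We use parameters $s\le\frac12$ and $t\ge2$, and take $\varepsilon\le s/2$.

*Step 1: decoupling.* As in [5, 7], introduce a variable that makes the sources conditionally independent:

$$Z=\sqrt\varepsilon\,C^{1/2}(X-Y)+G' .$$

Given $Z$, the vectors $X,Y$ are independent Gaussians with covariances $\Sigma_X,\Sigma_Y$. For each value of $Z$, apply Section 3 to $(X,W_X)$ and $(Y,W_Y)$. This defines $\Gamma_X(u)\preceq\Sigma_X$, $\Gamma_Y(u)\preceq\Sigma_Y$ and $\Delta(u)$ as functions of $Z$.

We have

$$\hat h(T|W)=\hat h(T|W,Z)+\hat I(T;Z|W),$$

$$\hat h(X,Y|W)=\hat h(X,Y|W,Z)+\tfrac12\hat I(T;Z|W)+\tfrac12\hat I(X,Y;Z|W,T).$$

By maximum entropy, $\hat I(X,Y;Z|W,T)\le\varepsilon\kappa$, where

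$$\kappa=\tau\big(C\operatorname{Cov}(X-Y|W,T)\big)=O(1).$$

Put $\varphi_X(u)=\hat h(X_u|W_X,Z)$, and define $\varphi_Y$ likewise. It follows that

$$\varepsilon\Phi\ge\mathbb E\Delta(\varepsilon)+\tfrac12\sum_{\bullet=X,Y}\big[\varphi_\bullet(\varepsilon)-(1-\varepsilon)\varphi_\bullet(0)\big]-\tfrac12\varepsilon\kappa .$$

Each $\varphi$ is finite and concave on $[0,\infty)$, since $J(u)$ decreases in $u$. By concavity and (5),

$$\begin{aligned}\frac{\varphi(\varepsilon)-(1-\varepsilon)\varphi(0)}\varepsilon&\ge\varphi(s)+(1-s)\frac{\varphi(s)-\varphi(0)}s\ge\varphi(s)+(1-s)\varphi'(s)\\&\ge\mathbb E\,\tau\big[\log(\Gamma(s)+s)+(1-s)(\Gamma(s)+s)^{-1}\big].\end{aligned}$$

For $\gamma\ge0$, the number $\log(\gamma+s)+(1-s)/(\gamma+s)$ is at least $\log\gamma$, and also at least $1+\log(1-s)\ge1-2s$. Hence

$$\Phi\ge\frac{\mathbb E\Delta(\varepsilon)}\varepsilon+1-2s+\tfrac12\sum_{\bullet=X,Y}\mathbb E\,\tau\log^+(\Gamma_\bullet(s)/e)-\frac\kappa2.\tag{13}$$

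In particular, $\mathbb E\Delta(s/2)\le\mathbb E\Delta(\varepsilon)=O(\varepsilon)$. Define

$$\omega=\varepsilon+\frac1t+\frac1s\sum_{\bullet=X,Y}\mathbb E\,\tau\big(\Gamma_\bullet(t)-\Gamma_\bullet(s)\big)+\mathbb E\|\Gamma_X(s)-\Gamma_Y(s)\|_1 .$$

Lemma 2 gives

$$\omega\le1/t+O_{s,t}(\sqrt\varepsilon).\tag{14}$$

We take $\varepsilon$ small enough that $\omega\le1$.

*Step 2: an estimate of $X$ with error covariance about $\Gamma_X$.* Obtain $X_t$ from $X_s$ by adding independent noise. Put

$$V=(Z,X_t),\qquad\mu_X=\mathbb E[X_s|W_X,V].$$

Given $Z$, the covariance of $X_s-\mu_X$ is

$$(t-s)-(t-s)^2J_X(t)=(t-s)(\Gamma_X(t)+s)(\Gamma_X(t)+t)^{-1}\preceq\Gamma_X(t)+s.\tag{15}$$

To bound $\kappa$, we must show that $\mu_X$ is nearly a function of $(W,T)$.

Given $(W,T)$, draw $V'$ from the conditional law of $V$, independently of everything else. The normalized information $\hat I$ between $V'$ and all the other variables is

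$$\hat I(V';W,T)=\hat I(V;W,T)\le\hat I(V;X,Y)=O(\varepsilon+1/t).\tag{16}$$

Also $\hat I(X_s;X_t|W_X,Z)=O(1/t)$. By (5) and (2),

$$\hat h(X_s|W_X,V,V')\ge\varphi_X(s)-O(\omega)\ge\mathbb E\,\tau\log(\Gamma_X(t)+s)-O(\omega).$$

Let $\Xi$ be the covariance, given $Z$, of the error in estimating $X_s$ from $(W_X,V,V')$. It is dominated by the covariance in (15). Maximum entropy gives $\mathbb E\,\tau\log\Xi\ge\hat h(X_s|W_X,V,V')$. So (2) gives $\mathbb E\,\tau(\Gamma_X(t)+s-\Xi)=O(\omega)$. The improvement in the estimate due to $V'$ is therefore small:

$$\|\mathbb E[X_s-\mu_X\,|\,W_X,V,V']\|^2=O(\omega).\tag{17}$$

Given $Z$, the vector $Y$ is independent of $(W_X,X_t)$. Moreover $\hat I(Y;Z)=O(\varepsilon)$. Thus (16) and (3) give

$$\|\mathbb E[Y\,|\,W_X,V,V']\|^2=O(\omega).\tag{18}$$

Let $\mu_X'$ be $\mu_X$ evaluated at $(W_X,V')$, and put $\xi=\mu_X-\mu'_X$. Given $(W,T)$, the vectors $\mu_X,\mu'_X$ are i.i.d. Hence

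$$\langle\xi,T\rangle=0,\qquad\langle\xi,\mu_X\rangle=\tfrac12\|\xi\|^2=\|\mu_X-\mathbb E[\mu_X|W,T]\|^2 .$$

Take the inner product of $\xi$ with

$$\sqrt2\,T=\mu_X+(X_s-\mu_X)+Y+(X-X_s+\sqrt{2\varepsilon}\,G_0).$$

Since $\xi$ is a function of $(W_X,V,V')$, (17) and (18) give $\|\xi\|^2\le\|\xi\|\cdot O(\sqrt\omega+\sqrt s)$. Therefore

$$\|\mu_X-\mathbb E[\mu_X|W,T]\|=O(\sqrt\omega+\sqrt s).\tag{19}$$

*Step 3: conclusion.* Define $\mu_Y$ in the same way, with independent noises. Estimate $X-Y$ by $\mathbb E[\mu_X-\mu_Y|W,T]$. By (19), the error is within $O(\sqrt\omega+\sqrt s)$ of $(X_s-\mu_X)-(Y_s-\mu_Y)$. Given $Z$, these two terms are independent and centered. So (15) gives

$$\kappa\le\mathbb E\,\tau\big(C(\Gamma_X(t)+\Gamma_Y(t))\big)+O(\sqrt\omega+\sqrt s)\le2\,\mathbb E\,\tau(C\Gamma_X(s))+O(\sqrt\omega+\sqrt s).$$

Insert this in (13). The map $\Gamma\mapsto\tau\log^+(\Gamma/e)$ is $1$-Lipschitz for $\|\cdot\|_1$, and $(\Gamma_X(s),\Gamma_Y(s))$ is feasible in (12) for each value of $Z$. Hence

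$$\Phi\ge F_*-O(\sqrt\omega+\sqrt s).$$

In view of (14), it remains to choose $s$, then $t$, then $\varepsilon_0$. ∎

### 5.2 Encoding the graph

Let $\Lambda=\operatorname{diag}(1,2,\dots,k)$. For a new small rational $\eta\le1/(4k)$, put $\lambda=\eta^{-4}$, $\theta=1-\eta^2q/k$, and

$$\Sigma_X=e^{\lambda+1}\Lambda,\qquad\Sigma_Y=\Sigma_X^{1/2}\big(1+4k^2\eta^2+\eta A\big)\Sigma_X^{1/2},\qquad C=\Sigma_X^{-1}\big(\lambda+\eta^2+\log\Lambda\big).$$

**Lemma 6.** One can compute $\eta$ such that:

(a) if $\mathcal M$ halts, some $\Gamma$ as in Proposition 5(a) has $F(\Gamma)\le\theta+\eta^4/2$;

(b) otherwise $F_*\ge\theta+\eta^4$.

*Proof.* (a) Let $\Pi=\bigoplus_vP_v$, with $P_v$ from Lemma 1(a). It commutes with $\Lambda$, and satisfies $\Pi A\Pi=0$ and $\tau\Pi=q/k$. Put $\Gamma=\Sigma_X\Pi+(1-\Pi)$. Then $1\preceq\Gamma\preceq\Sigma_X$, and

$$F(\Gamma)=\tau\big[\Pi(1-\eta^2+\Sigma_X^{-1})+(1-\Pi)(1-C)\big]\le\theta+e^{-\lambda-1}\le\theta+\eta^4/2 .$$

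For $\Gamma\preceq\Sigma_Y$ it suffices that $4k^2\eta^2+\eta A+\frac12(1-\Pi)\succeq0$. Take a vector whose components in the range and kernel of $\Pi$ have lengths $y$ and $z$. Since $\Pi A\Pi=0$ and $A$ has operator norm at most $k$, the quadratic form is at least $4k^2\eta^2y^2-2k\eta yz+\frac14z^2\ge0$.

(b) Constants here depend only on $k$. Suppose a feasible pair $\Gamma,\Gamma'$ has value at most $\theta+\eta^4$ in (12). Put

$$P=\Sigma_X^{-1/2}\Gamma\Sigma_X^{-1/2},\qquad P'=\Sigma_X^{-1/2}\Gamma'\Sigma_X^{-1/2}.$$

Then $0\preceq P\preceq1$. Let $\Pi$ be the spectral projection of $P$ for $[\lambda^{-2},1]$.

The matrix $\Gamma/e$ has the same eigenvalues as $e^\lambda P^{1/2}\Lambda P^{1/2}$. Compress the latter to the range of $\Pi$. Eigenvalue interlacing gives

$$\tau\log^+(\Gamma/e)\ge\lambda\tau\Pi+\tau(\Pi\log P)+\tfrac1N\log\det\big(\Pi\Lambda\Pi|_{\operatorname{ran}\Pi}\big).$$

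Let $(z_i)$ be an orthonormal eigenbasis of $\Pi\Lambda\Pi$ on $\operatorname{ran}\Pi$. Since $\log''\le-k^{-2}$ on $[1,k]$,

$$\log(z_i^{\mathsf T}\Lambda z_i)\ge z_i^{\mathsf T}(\log\Lambda)z_i+\frac{|(1-\Pi)\Lambda z_i|^2}{2k^2}.$$

The determinant term is therefore at least $\tau(\Pi\log\Lambda)+\|[\Lambda,\Pi]\|_2^2/(4k^2)$.

Next, $P\preceq\Pi P+\lambda^{-2}$ and $\Pi P\preceq\Pi$ give

$$\tau(C\Gamma)\le\lambda\tau(\Pi P)+\eta^2\tau\Pi+\tau(\Pi\log\Lambda)+O(\eta^4).$$

Finally, $\lambda(1-y)+\log y\ge1-y$ on $[\lambda^{-2},1]$, by concavity and a check at the endpoints. Together these bounds show that

$$\theta+\eta^4\ge1-\eta^2\tau\Pi+\tau(\Pi-\Pi P)+\frac{\|[\Lambda,\Pi]\|_2^2}{4k^2}+\|\Gamma-\Gamma'\|_1-O(\eta^4).$$

Since $\Sigma_X\succeq1$, we conclude that

$$\tau\Pi\ge q/k-O(\eta^2),\qquad\|[\Lambda,\Pi]\|_2=O(\eta),\qquad\|P'-\Pi\|_1=O(\eta^2).$$

Let $\Pi_0=\bigoplus_vP_v$ be the block diagonal part of $\Pi$. Then $0\preceq P_v\preceq1$ and $\|\Pi-\Pi_0\|_2\le\|[\Lambda,\Pi]\|_2=O(\eta)$.

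The constraint $\Gamma'\preceq\Sigma_Y$ gives

$$\eta\,\Pi A\Pi\succeq\Pi(P'-\Pi)\Pi-4k^2\eta^2\Pi .$$

So the negative part of $\Pi A\Pi$ has normalized trace $O(\eta)$. As $A$ has zero diagonal, we also have $\tau(\Pi A\Pi)=\tau(A(\Pi-\Pi_0))=O(\eta)$. Thus $\|\Pi A\Pi\|_1=O(\eta)$, and

$$\sum_{u,v}A_{uv}\tau(P_uP_v)=k\,\tau(\Pi_0A\Pi_0A)=k\|\Pi A\Pi\|_2^2+O(\eta)=O(\eta).$$

Because $P_v^2\preceq P_v$,

$$\|1-P_x\|_2^2\le1-\tau P_x+\sum_{u\ne v\in x}\tau(P_uP_v).$$

Also $\sum_x\tau P_x=k\tau\Pi\ge q-O(\eta^2)$. Hence $\mathcal E((P_v)_v)=O(\eta)$. For $\eta$ below a computable threshold, this contradicts Lemma 1(b). ∎

## 6. Finite alphabets

### Proof of Theorem B

Use the matrices of Lemma 6. Choose a rational $\varepsilon$ for which both errors in Proposition 5 are at most $\eta^4/8$, and put $w=(1-\varepsilon)/2$. Then

$$\Psi(W):=\frac1n\big[wI(X,Y;W)-I(T;W)\big]=\frac k2\Big[\varepsilon\Phi(W)-\hat h(T)+(1-\varepsilon)\hat h(X,Y)\Big].$$

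The two unconditional entropies are computable and do not depend on $n$. So we can compute numbers $\alpha<\beta$ with the following properties.

* If $\mathcal M$ halts, the Gaussian channels of Proposition 5(a) give $\Psi(U)\le\alpha$.
* Otherwise $\Psi(W)\ge\beta$ for all finite-valued messages.

**Quantization.** The block length in the halting case is unknown, so all estimates must be uniform in $n$. Write $V=(X,Y)$. Round each coordinate of $T$ and $V$ to the nearest point of $2^{-j}\mathbb Z\cap[-2^j,2^j]$, obtaining $\bar T$ and $\bar V=(\bar X,\bar Y)$. The law $\bar p$ of $(\bar T,\bar X,\bar Y)$ is positive and computable. The single-letter quantities

$$e_j=\mathbb E|V-\bar V|^2,\qquad i_j=I(T;V)-I(\bar T;\bar V)$$

are computable and tend to zero.

Suppose $\mathcal M$ does not halt. Messages computed from $\bar X,\bar Y$ are also messages computed from $X,Y$. They satisfy $I(\bar T;W)\le I(T;W)$ and $I(X,Y;W)\le\log(|\mathcal W_1||\mathcal W_2|)$. By (1),

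$$R_w(\bar p)\ge H(\bar T)+\beta .$$

Suppose $\mathcal M$ halts. Use the separate test channels $\bar U=Q^{1/2}\bar V+G$. Berger–Tung coding for the helpers and Slepian–Wolf coding for $\bar T$ [26] give

$$R_w(\bar p)\le H(\bar T)+\frac1n\big[wI(\bar V;\bar U)-I(\bar T;\bar U)\big].$$

(Real-valued $\bar U$ is allowed by quantizing it finely.) Data processing gives

$$I(T;\bar U)-I(\bar T;\bar U)\le I(T;\bar V|\bar T)\le n\,i_j .$$

Let $\bar\Theta$ be the error covariance of the best linear estimate of $T$ from $\bar U$. Maximum entropy gives

$$I(\bar V;\bar U)\le\tfrac12\log\det\operatorname{Cov}(\bar U),\qquad I(T;\bar U)\ge\tfrac12\log\frac{\det\operatorname{Cov}(T)}{\det\bar\Theta}.$$

Both are equalities when $\bar V$ is replaced by $V$. Since $Q\preceq1$ and rounding acts letter by letter, the covariances of $(T,\bar U)$ and $(T,U)$ differ by $O(\sqrt{e_j})$ in operator norm. Moreover $\operatorname{Cov}(\bar U)\succeq1$ and $\bar\Theta\succeq\varepsilon$. So each right side is within $n\cdot O(\sqrt{e_j})$ of its Gaussian value, with a constant depending only on the Gaussian source. Therefore

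$$R_w(\bar p)\le H(\bar T)+\alpha+i_j+O(\sqrt{e_j}).$$

Choose $j$ so that the error is below $(\beta-\alpha)/2$. A computable gap remains.

**Rational probabilities.** Suppose $p'\ge(1-\zeta)p''$ entrywise. With common randomness, encoders of $p''$ can simulate $p'$: at each time, with probability $\zeta$, they replace the source triple by a commonly drawn triple. Run a code for $p'$ on the result. Given the common randomness, the erased symbols of $X_0$ add at most $n\zeta\log|\mathcal X_0|$ to the conditional entropy in (1). Fixing the best value of the randomness gives

$$R_w(p'')\le R_w(p')+\zeta\log|\mathcal X_0| .$$

Since $\bar p$ is positive, this applies in both directions to $\bar p$ and a close rational approximation $p$. We can choose $p$ so that a computable gap remains.

**Amplification.** We have $R_w(p^{\otimes r})=rR_w(p)$. Choose $r$ so that the gap exceeds $b+2$, and then choose the integer $a$. ∎

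### Proof of Corollary C

Take $p,w$ from Theorem B and identify $\mathcal X_0$ with $\mathbb Z_d$. Consider the following network, in which $(X_0,X_1,X_2)\sim p$ is i.i.d. noise. The sender inputs $z\in\mathbb Z_d$, and the receiver observes $z+X_0$. Relay $i$ observes $X_i$ and has a noiseless link with alphabet size $M_i$ to the receiver. Let $\mathsf C(M_1,M_2)$ be the capacity. We claim that

$$R_w(p)\le\min_{M_i\le|\mathcal X_i|+1}\big[\log d-\mathsf C(M_1,M_2)+w\log(M_1M_2)\big]\le R_w(p)+\log2.\tag{20}$$

Let $W$ be the relays' transmissions. By Fano's inequality, a reliable code has rate at most $\log d-H(X_0^n|W)/n+o(1)$. With (1), this proves the left inequality.

For the right inequality, take a triple $(R_0,R_1,R_2)$ attaining $R_w(p)$. It has $R_i\le\log|\mathcal X_i|$. Put $M_i=\lfloor e^{R_i}\rfloor+1$, so that $R_i<\log M_i\le R_i+\log2$. The relays send their helper messages with a delay of one block. Random coding over blocks with uniform inputs then gives $\mathsf C\ge\log d-R_0$. Since $2w<1$, (20) follows.

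The minimum in (20) is over a finite set. An algorithm approximating capacity to within a fixed error would therefore approximate $R_w(p)$ to within a fixed error. By Theorem B with $b$ large, it would decide the halting problem. ∎
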